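# Maximum Likelihood for One Large Network with Strong Strategic Interaction

Claude

*Autonomous unpublished manuscript*

**Abstract.** When the value of a link depends on other links, one taste shock can rewire an entire network, and network moments need not obey a law of large numbers. I show that preferences can nevertheless be estimated from a single sparse network, at any strength of interaction, provided the network maximizes the potential of the game or total surplus. The main tool is a deterministic inequality: the exact log-likelihood is at least as curved as a weighted logit pseudo-likelihood. With $N$ agents, the mean squared error of the maximum likelihood estimate is $O(\log N/N)$ uniformly and $O(1/N)$ on average over the parameter space. It is uniformly $O(1/N)$, which is optimal, in leading specifications. I also provide (i) convex finite-sample confidence sets, (ii) polynomial time computation under complementarities, (iii) consistency under arbitrary selection among approximate maximizers, and (iv) consistency with agent fixed effects.

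## 1 Introduction and summary

Whether two firms contract, or two students become friends, often depends on which other relationships exist. Graham (2019) calls for empirical models of network formation that combine such interdependence with microeconomic foundations and unobserved heterogeneity, and that can actually be estimated. With complete information and one observed network there are three obstacles. Equilibria are not unique, links may be dependent at long range, and the likelihood is a high-dimensional integral.

Much research addresses the first obstacle using bounds (e.g., Miyauchi, 2016; de Paula et al., 2018; Sheng, 2020). Gao and Li (2026) construct confidence sets that are valid in one network under any selection rule and any dependence, but their restrictions in general only partially identify preferences.

Convergence rates require dealing with the second obstacle. Leung (2019) and Leung and Moon (2026) prove limit theorems when interactions are *subcritical*, so that chains of best responses die out, and selection is decentralized. Gao, Li and Xu (2026) use these conditions to justify estimating the probabilities in their identification analysis with fixed effects. Menzel (2021) does not limit the strength of interaction. His central limit theorem concerns an exchangeable many-agent limit with finitely many types, and requires selection to be independent of payoffs. Mele (2017) obtains an exponential family by redrawing shocks at every meeting, which removes persistent pair-specific tastes.

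I keep the persistent shocks and complete the model with a standard refinement: the network maximizes the potential. I then show that no restriction on the strength of dependence is needed. The results cover spatial and non-spatial networks, externalities of either sign, and parameters at which even the density of the network has no deterministic limit. To my knowledge they are the first convergence rates for maximum likelihood in complete-information network formation that hold at every interaction strength.

The argument has four parts. Section 3 bounds the curvature of the log-likelihood from below, for every network. Section 4 turns this bound into rates, confidence sets and an algorithm. Section 5 weakens the selection assumption. Section 6 adds unobserved heterogeneity. Throughout, shocks are logistic, and I do not claim a normal limit distribution.

## 2 Model, examples and notation

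### 2.1 Notation

There are $N\ge2$ agents and a known set $E$ of $n$ dyads that are able to link; $E$ may contain all dyads. A network is a set $d\subseteq E$. Write $d+e$ and $d-e$ for the networks with dyad $e$ added and deleted. A network is *feasible* if no degree exceeds $\bar L\in\{1,2,\dots,\infty\}$. I condition on all covariates. Define

$$Q_\theta(d)=\theta'S(d)+\sum_{e\in d}Y_e,\qquad Y_e=a_e+\varepsilon_e .\tag{1}$$

Here $S$ is a known $p$-vector of network statistics with $S(\emptyset)=0$. The $a_e\le0$ are known offsets that govern sparsity, and $q_e=\exp(a_e)$. The $\varepsilon_e$ are i.i.d. logistic, with distribution function $\Lambda$ and density $f=\Lambda(1-\Lambda)$. Agents observe them and the econometrician does not. The parameter space $\Theta$ is compact and convex with non-empty interior.

Except in Section 5, the observed network $D$ is the almost surely unique feasible maximizer of $Q_{\theta_0}$. Let

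$$\ell(\theta;d)=\log \Pr\nolimits_\theta(D=d),\qquad \mathrm{LR}(\theta;d)=\max_{\vartheta\in\Theta}\ell(\vartheta;d)-\ell(\theta;d).$$

The estimate $\hat\theta$ is any point of $\Theta$ with $\mathrm{LR}(\hat\theta;D)\le1$.

Call $e$ *switchable* in $d$ if $d+e$ is feasible, and in that case put $z_e(d)=S(d+e)-S(d-e)$. Let $M=2+\sup|\theta'z_e(d)|$, the supremum being over $\Theta$, feasible $d$ and switchable $e$. Call $e$ *weak* if $Y_e\le-M$ and *strong* if $Y_e\ge M$. Deleting a weak link, or feasibly adding a strong one, strictly raises $Q_\theta$. This remains true if each shock is perturbed by at most one.

The letters $c$ and $C$ denote positive constants that depend only on the constants in the maintained assumptions.

### 2.2 Examples

**Potential games.** Suppose the sum of the marginal utilities of $i$ and $j$ from link $ij$ is $Q_\theta(d+ij)-Q_\theta(d-ij)$. Then $Q_\theta$ is a potential (Monderer and Shapley, 1996), and its local maxima are the networks that are pairwise stable with transfers. Including the triangle count in $S$ gives the taste for friends in common in equation (4) of Graham (2019). The two-star count gives popularity or congestion. The global maximizer is the equilibrium selected by noisy best response dynamics as the noise vanishes (Blume, 1993; cf. Ui, 2001).

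**Efficient networks and matching.** If $Q_\theta$ is total surplus, then $D$ is the efficient network. With $E$ bipartite, $\bar L=1$ and $S$ linear, $D$ is the stable matching of Shapley and Shubik (1971) with pair-specific shocks. Such shocks are excluded by the separability assumption common in empirical work (see Chiappori et al., 2026).

### 2.3 Two difficulties

First, *there may be no law of large numbers*. Let $E$ be a 3-regular expander, $a_e=0$, $S=(\#\text{links},\#\text{two-stars})'$ and $\theta=(-2\gamma,\gamma)'$. Then $\theta'S(d)$ is $-\gamma$ times the number of agents of degree one or two. These agents separate those of degree zero from those of degree three. By expansion there are at least $cN$ of them whenever $|d|/n\in[1/4,3/4]$.

With probability tending to one, $\sum_e|\varepsilon_e|\le2n$. For large fixed $\gamma$ every such $d$ is then worse than the empty network. The law of $D$ is invariant under complementation in $E$. Hence $|D|/n$ is below $1/4$ or above $3/4$, each with probability tending to one half. Theorem 2 gives a $\sqrt N$ rate in this example.

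Second, *some restriction on selection is necessary*. Let $E$ consist of disjoint paths of length two, with the same $S$ and $\theta=(\beta,\gamma)'$, $\gamma>0$. Under pairwise stability each one-link outcome has probability $\Lambda(\beta)[1-\Lambda(\beta+\gamma)]$. The empty and complete outcomes are both stable with positive probability. Small movements along a level curve of this expression can therefore be offset exactly by changing an interior selection probability (cf. Tamer, 2003).

## 3 The curvature of the likelihood

### 3.1 A lower bound

Fix a feasible $d$ and a switchable $e$. Replace $\varepsilon_e$ by the value $-a_e-\theta'z_e(d)$, at which $d+e$ and $d-e$ are tied. Let $\mathcal H_e$ be the event that $d$ is a maximizer after this replacement, and put

$$\pi_e(\theta;d)=\Pr\nolimits_\theta(\mathcal H_e\mid D=d).$$

This is the probability that dyad $e$, when pushed to switch, switches alone.

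**Theorem 1 (Curvature).** *For every statistic $S$ and every feasible $d$, the function $\ell(\cdot;d)$ is concave. Along every line, in the sense of distributions,*

$$-\nabla^2\ell(\theta;d)\ \succeq\sum_{e\ \mathrm{switchable}}\pi_e(\theta;d)\,f\big(a_e+\theta'z_e(d)\big)\,z_e(d)z_e(d)'.\tag{2}$$

*Proof.* See Appendix A.1.

With every $\pi_e$ set to one, the right side of (2) is the information matrix of a logit fit of links on $z_e(d)$. Without externalities or degree caps, (2) is therefore an equality. In general the theorem says that dyads which switch alone contribute their full logit information, and that cascades, however large, cannot cancel it.

### 3.2 Shields

The weights $\pi_e$ depend on the entire game, but they have local lower bounds.

**Definition 1 (Shield).** Let $e\notin d$ be switchable. A *shield* for $(d,e)$ is a pair of sets $\mathcal N^1\subseteq d$ and $\mathcal N^0\subseteq E\setminus(d+e)$ with the following property. For every feasible $d'$ disjoint from $\mathcal N^0$, the network $(d'\cup\mathcal N^1)+e$ is feasible and has the same $z_e$ as $d$. The *weight* of the shield is

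$$\omega=\exp\Big(-2M|\mathcal N^1|-\exp(M)\sum_{g\in\mathcal N^0}q_g\Big).$$

**Lemma 1 (Shielding).** *If $(d,e)$ has a shield of weight $\omega$, then for all $\theta\in\Theta$:*

*(i) $\pi_e(\theta;d)$ and $\pi_e(\theta;d+e)$ are at least $\omega\exp(-2M)$;*

*(ii) $|\ell(\theta;d+e)-\ell(\theta;d)-a_e|\le3M-\log\omega$.*

*Proof.* See Appendix A.2.

### 3.3 Finite-sample inference

**Lemma 2 (Likelihood Ratio).** *Let $\kappa=p+p\log(1+3Mn/p)$. For all $x\geq0$,*

$$\sup_{\theta\in\Theta}\Pr\nolimits_\theta\big(\mathrm{LR}(\theta;D)>x\big)\le \exp(\kappa-x),\qquad \frac1{|\Theta|}\int_\Theta\Pr\nolimits_\theta\big(\mathrm{LR}(\theta;D)>x\big)\,\mathrm d\theta\le2^p\exp(-x/2).$$

*Proof.* See Appendix A.3.

It follows that

$$\mathcal C_\alpha=\{\theta\in\Theta:\ \mathrm{LR}(\theta;D)\le\kappa+\log(1/\alpha)\}$$

is a convex confidence set with coverage at least $1-\alpha$ at every $N$.

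Curvature converts Lemma 2 into a bound on estimation error. If $\ell(\theta;d)+\theta'H\theta$ is concave on $\Theta$, then evaluating it at a midpoint gives

$$(\theta-\vartheta)'H(\theta-\vartheta)\le2\,[\mathrm{LR}(\theta;d)+\mathrm{LR}(\vartheta;d)],\qquad\theta,\vartheta\in\Theta.\tag{3}$$

### 3.4 Further reading

Concavity alone follows from Prékopa (1973). It has been used for randomly perturbed optimization by Papandreou and Yuille (2011), for coarsened data by Fotakis et al. (2021), and for bounds in games by Koh (2022). It does not show that one network is informative, which is the role of (2).

My proof starts from the second-derivative formula for log-concave marginals (Ball et al., 2003; Cordero-Erausquin et al., 2004). Magazinov and Peled (2020) and Cordero-Erausquin and Eskenazis (2025) give other refinements of Prékopa's theorem. The first bound in Lemma 2 is a standard universal coding argument (Shtarkov, 1987). Chatterjee (2007) obtains $\sqrt N$ rates without weak dependence for Ising models, using explicit conditional probabilities that are unavailable here.

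## 4 Estimation in sparse networks

In this section $p$ and $\Theta$ are fixed, while $E$, $S$ and the offsets may vary with $N$.

**Assumption 1 (Sparsity).** For every agent $i$, $\sum_{e\ni i}q_e\le\lambda$.

This covers $a_e=-\log N$ on the complete graph, offsets that decline with distance, and $a_e=0$ on an $E$ of bounded degree.

Fix $r\ge1$. Let $B_e(d)$ be the set of agents within distance $r$ of an endpoint of $e$ in $d-e$.

**Assumption 2 (Local Externalities).** $\|z_e(d)\|\le b$, and $z_e(d)$ depends on $d$ only through the subgraph of $d-e$ induced by $B_e(d)$.

Counts of connected subgraphs satisfy this when degrees are bounded, either by $\bar L$ or by $E$.

Fix a finite $L\le\bar L$. Call $e$ *slack* in a network $d$, feasible or not, if every agent in $B_e(d)$ has degree at most $L$ in $d+e$. In that case $z_e(d)$ is defined through the induced subgraph. Let $G=\{e:Y_e>0\}$. This is a dyadic logit network with independent links.

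**Assumption 3 (Rank).** For some $c_0>0$,

$$\sum_eq_e\,\mathbb E\big[\mathbf 1(e\text{ slack in }G)\,z_e(G)z_e(G)'\big]\succeq c_0NI_p.$$

This condition involves neither $\theta$ nor the equilibrium. For example, let $E$ have degrees at most $L$ and at least $cN$ triangles, with $a_e=0$, and let $S$ count links, two-stars and triangles. On a dyad lying in a triangle, $z_e(G)'$ takes each of the values $(1,0,0)$, $(1,1,0)$ and $(1,2,1)$ with probability at least $c$. So Assumption 3 holds.

None of $\lambda$, $b$, $r$ or $\Theta$ is required to be small.

**Theorem 2 (Rates at Any Interaction Strength).** *Let Assumptions 1 to 3 hold.*

*(i) $\sup_{\theta\in\Theta}\mathbb E_\theta\|\hat\theta-\theta\|^2\le C\log N/N$. With probability at least $1-C/N$, the squared diameter of $\mathcal C_\alpha$ is at most $C\log(N/\alpha)/N$.*

*(ii) $|\Theta|^{-1}\int_\Theta\mathbb E_\theta\|\hat\theta-\theta\|^2\,\mathrm d\theta\le C/N$.*

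*(iii) Write $\theta'S(d)=\sum_{e\in d}x_e'\beta+\sum_{j=1}^J\gamma_jT_j(d)$, and suppose $\gamma_j\ge\underline\gamma>0$ on $\Theta$. Suppose also that either*

- *(a) $J\le1$, or*
- *(b) every $T_j$ is supermodular, $\bar L=\infty$ and $n\le\lambda N$.*

*Then $\sup_{\theta\in\Theta}\mathbb E_\theta\|\hat\theta-\theta\|^2\le C/N$. Moreover every estimator of any one coordinate of $\theta$ has worst-case mean squared error at least $c/N$.*

*Proof.* See Appendix A.4.

In case (a) the statistic $T_1$ is unrestricted beyond Assumptions 2 and 3, so the externality may have either sign. The case $J=0$ includes matching. Case (b) includes any combination of connected (partial) subgraph counts with positive coefficients on an $E$ of bounded degree.

**Computation.** Suppose $Q_\theta$ can be maximized in polynomial time. This is so if it is supermodular and $\bar L=\infty$, or if $S$ is linear and $\bar L$ is arbitrary (Schrijver, 2003). The likelihood is then the integral of a log-concave density over a polyhedron with a polynomial time membership test. The polyhedron contains an explicit orthant, on which all links of $d$ are strong and all other dyads weak. It can be truncated to a box of polynomial size with negligible relative error.

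Such integrals can be approximated to relative error $\xi$ in randomized time polynomial in $n$, $\max_e|a_e|$ and $1/\xi$ (Lovász and Vempala, 2006). By (8) below, a grid of mesh $c/n$ contains a point with $\mathrm{LR}\le1/2$. Hence, for fixed $p$, $\hat\theta$ is computable in randomized polynomial time at every interaction strength.

## 5 Approximate maximization and measurement error

Exact maximization asks for considerable coordination. The same estimate remains consistent when the shortfall per agent vanishes, however the network is selected. The econometrician need not know the shortfall.

**Theorem 3 (Robustness).** *Let Assumptions 1 to 3 hold with $\bar L<\infty$, and let $\delta,\eta\in(0,1]$. Let $D$ be any random feasible network, depending on the shocks in any way. Suppose that, with probability at least $1-\alpha$, $D$ differs in at most $\eta N$ dyads from a feasible $\tilde D$ satisfying*

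$$Q_{\theta_0}(\tilde D)\ge\max_dQ_{\theta_0}(d)-\delta N.$$

*Then, with probability at least $1-\alpha-C/N$,*

$$\|\hat\theta-\theta_0\|^2\le C\Big(\frac{\log N}N+\sqrt\delta+\eta\Big).$$

*Proof.* See Appendix A.5.

Local coordination can be enough for the hypothesis. Partition the agents into groups, and let $\zeta N$ be the sum of $q_e$ over dyads that cross groups. Suppose $D$ is pairwise stable, and no group can raise $Q_{\theta_0}$ by severing its outside links and rewiring internally. Appendix A.5 shows that

$$\mathbb E\big[\max_dQ_{\theta_0}(d)-Q_{\theta_0}(D)\big]\le C\zeta N.\tag{4}$$

For agents on a lattice with links of bounded range, $\zeta\to0$ when the groups are boxes whose size grows, however slowly. Every selection among such networks then yields a consistent $\hat\theta$.

## 6 Incorporating unobserved heterogeneity

Now let $\bar L=\infty$, $a_e=0$ and

$$Q_\theta(d)=\sum_{ij\in d}\big(U_i+U_j+x_{ij}'\beta+\varepsilon_{ij}\big)+\gamma\cdot\#\{\text{triangles in }d\}.$$

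This is the model of Graham (2017) with a taste for transitivity, played on $E$. Treat the $U_i$ as parameters, so that $\theta=(U',\beta',\gamma)'\in[-b,b]^p$, with $\dim\beta$ fixed and $\|x_e\|\le b$.

**Assumption 4 (Design).**

1. $\lambda_N=n/N\to\infty$.
2. Each dyad lies in at most $\tau$ triangles of $E$, and at least $c_0n$ dyads lie in one.
3. For all $\beta$, $\min_{u\in\mathbb R^N}\sum_{ij\in E}(x_{ij}'\beta+u_i+u_j)^2\ge c_0n\|\beta\|^2$.

Thus agents have a growing number of linking opportunities, while two agents who can link have a bounded number of possible mutual friends. The coefficient $\gamma$ is not scaled down with $N$.

**Theorem 4 (Fixed Effects).** *Under Assumption 4, for large $N$ and uniformly in $\theta_0$, with probability at least $1-2\exp(-N)$,*

$$\|\hat\beta-\beta_0\|^2+(\hat\gamma-\gamma_0)^2\le C\,\frac{\log\lambda_N}{\lambda_N}.$$

*Proof.* See Appendix A.6.

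The effects may depend on the covariates in any way, and $\lambda_N$ may grow arbitrarily slowly.

## 7 Open questions

I do not know whether the logarithm in Theorem 2(i) is necessary with several externalities of mixed sign. Nor do I know when $\hat\theta$ is asymptotically normal. The constants obtained from shields deteriorate quickly with $M$. They do not enter $\mathcal C_\alpha$, whose size adapts to the actual curvature. The algorithm of Section 4 establishes tractability, and a practical implementation remains to be developed. Finally, non-transferable utility destroys the convexity used here, and would require a different argument.

## A Appendix

### A.1 Proof of Theorem 1

Fix $d$ and a line $\theta(t)=\theta+tv$. Dots denote derivatives in $t$. Put $\sigma_e=1$ if $e\in d$ and $\sigma_e=-1$ otherwise. The variables $y_e=\sigma_e\varepsilon_e$ are i.i.d. logistic. For each feasible $d'\ne d$ let $A=d\triangle d'$, $y(A)=\sum_{e\in A}y_e$ and

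$$b_A(t)=\theta(t)'[S(d')-S(d)]-\sum_{e\in A}\sigma_ea_e.$$

Then $d$ is a maximizer if and only if $y(A)\ge b_A(t)$ for all such $A$. The singletons are the switchable dyads, and for them $b_e=-\sigma_e(a_e+\theta(t)'z_e(d))$.

**Step 1: smoothing.** Choose a smooth $w$ that vanishes on $[0,\infty)$, with $w''$ positive on $(-1,0)$, zero elsewhere, and of integral one. Define

$$W(t,y)=-\sum_e\log f(y_e)+\sum_Aw\big(k[y(A)-b_A(t)]\big),\qquad \ell_k(t)=\log\int \exp(-W)\,\mathrm dy.$$

By dominated convergence, $\ell_k(t)\to\ell(\theta(t);d)$ as $k\to\infty$. Let $\mathbb E_k$ denote expectation under the density $\exp(-W-\ell_k)$. Since $\dot W$ and $\ddot W$ are bounded,

$$-\ddot\ell_k=\mathbb E_k\ddot W-\mathrm{Var}_k\dot W.$$

**Step 2: a variational formula.** Let $\mathcal L=\Delta-\nabla W\cdot\nabla$, acting in $y$. For $u\in C_c^\infty$ and smooth $g$, integration by parts gives

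$$\mathbb E_k[g\mathcal Lu]=-\mathbb E_k[\nabla g\cdot\nabla u],\qquad \mathbb E_k(\mathcal Lu)^2=\mathbb E_k\big[\|\nabla^2u\|_F^2+\nabla u'\,\nabla^2W\,\nabla u\big].$$

The functions $\mathcal Lu$ are dense among mean zero, square integrable functions. Indeed, a function $g$ orthogonal to all of them is smooth and solves $\mathcal Lg=0$, by elliptic regularity. Then $\mathbb E_k\|\nabla(\chi g)\|^2=\mathbb E_k[g^2\|\nabla\chi\|^2]$ for every cutoff $\chi$, which forces $g$ to be constant.

Now expand $\mathbb E_k(\dot W-\mathbb E_k\dot W-\mathcal Lu)^2$, whose infimum over $u$ is zero. Writing $F=\nabla u$ and using $(-\log f)''=2f$, we get

$$-\ddot\ell_k=\inf_u\mathbb E_k\Big[\sum_e2f(y_e)F_e^2+\sum_{e,g}(\partial_gF_e)^2+\sum_Ak^2w''\big(k[y(A)-b_A]\big)\big(F(A)-\dot b_A\big)^2\Big].$$

Every term is non-negative. Keeping only those that involve a single switchable dyad gives

$$-\ddot\ell_k\ge\inf_u\sum_{e\ \mathrm{switchable}}\mathbb E_k\Big[2f(y_e)F_e^2+(\partial_eF_e)^2+k^2w''\big(k[y_e-b_e]\big)(F_e-\dot b_e)^2\Big].\tag{5}$$

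**Step 3: one dimension.** I claim that for all $h\in C_c^1(\mathbb R)$ and all real $s$ and $\nu$,

$$\int_{s-1/k}^\infty\Big[2fh^2+h'^2+k^2w''\big(k[y-s]\big)(h-\nu)^2\Big]f\exp\big(-w(k[y-s])\big)\,\mathrm dy\ \ge\ \frac{(1-\Lambda(s))f(s)\,\nu^2}{1+15/k}.\tag{6}$$

On $[s,\infty)$ the terms in $w$ vanish. Integration by parts, using $((1-\Lambda)f)'=(1-\Lambda)(1-3\Lambda)f$, gives

$$0\le\int_s^\infty\big(h'+(1-\Lambda)h\big)^2f=\int_s^\infty(h'^2+2fh^2)f-(1-\Lambda(s))f(s)h(s)^2.$$

On $[s-1/k,s]$ the weight $f\exp(-w)$ is at least $f(s)\exp(-2)$. Put $\phi(x)=h(s+x/k)-\nu$. For $x\in[-1,0]$ we have $\phi(0)^2\le2\phi(x)^2+2\int_{-1}^0\phi'^2$. Integrating against $w''$ gives $\phi(0)^2\le2\int_{-1}^0(w''\phi^2+\phi'^2)$. Since $2\exp(2)<15$, this interval contributes at least $kf(s)(h(s)-\nu)^2/15$.

Adding the two contributions and minimizing over $h(s)$ proves (6).

**Step 4: the limit.** Let $\mathcal H_{e,k}$ be the set of $y_{-e}$ for which all constraints other than $\{e\}$ hold when $y_e=b_e-1/k$. For such $y_{-e}$, and $y_e\ge b_e-1/k$,

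$$\exp(-W)=\exp\big(-w(k[y_e-b_e])\big)\prod_gf(y_g).$$

Restrict the $e$th expectation in (5) to this region and apply (6) for each $y_{-e}$. This gives

$$-\ddot\ell_k\ge\frac{\exp(-\ell_k)}{1+15/k}\sum_{e\ \mathrm{switchable}}\Pr(\mathcal H_{e,k})\,(1-\Lambda(b_e))\,f(b_e)\,\dot b_e^2.\tag{7}$$

Every constraint other than $\{e\}$ involves a coordinate of $y_{-e}$, so $\mathcal H_{e,k}$ increases to $\mathcal H_e$ up to a null set. On $\mathcal H_e$, the network $d$ is a maximizer exactly when $y_e\ge b_e$. Hence $\Pr(\mathcal H_e)(1-\Lambda(b_e))=\pi_e\exp(\ell)$.

The right side of (7) therefore converges pointwise to $\sum_e\pi_ef(b_e)(v'z_e)^2$. Integrate against a non-negative test function and apply Fatou's lemma. The left side converges because the concave functions $\ell_k$ converge locally uniformly. Since $f$ is even, this is (2). ∎

### A.2 Proof of Lemma 1

Let $\mathbb D_0$ be the set of feasible networks that agree with $d$ on $\mathcal N^0\cup\mathcal N^1\cup\{e\}$. Let $\mathcal R$ be the event that $d$ maximizes $Q_\theta$ over $\mathbb D_0$. Let $\mathcal E$ be the event that all of $\mathcal N^1$ is strong and all of $\mathcal N^0$ weak. Then $\mathcal R$, $\mathcal E$ and $\varepsilon_e$ are independent. Put $\rho=\Lambda(a_e+\theta'z_e(d))$ and $\Pi=\Pr(\mathcal R)\prod_{g\in\mathcal N^1}\Lambda(a_g+M)$.

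By Definition 1, adding $e$ to any member of $\mathbb D_0$ is feasible and changes $Q_\theta$ by the same amount, $Y_e+\theta'z_e(d)$. So $\mathcal R$ holds whenever $d$ or $d+e$ is a maximizer. Since maximizers have no weak links,

$$\Pr\nolimits_\theta(D=d)\le\Pi,\qquad\Pr\nolimits_\theta(D=d+e)\le\Lambda(a_e+M)\,\Pi.$$

On $\mathcal E$ every maximizer avoids $\mathcal N^0$, and therefore contains $\mathcal N^1$. On $\mathcal E\cap\mathcal R$, then, $d$ is a maximizer if $Y_e+\theta'z_e\le0$, and $d+e$ is one if $Y_e+\theta'z_e\ge0$. In particular $\mathcal H_e$ holds for both networks.

Because $\log\Lambda$ is 1-Lipschitz and $1-\Lambda(x)\ge\exp(-\exp x)$, we have $\Pr(\mathcal E\cap\mathcal R)\ge\omega\Pi$. Thus

$$\Pr\nolimits_\theta(\mathcal H_e,\,D=d)\ge\omega(1-\rho)\Pi,\qquad\Pr\nolimits_\theta(\mathcal H_e,\,D=d+e)\ge\omega\rho\,\Pi.$$

Both claims follow by taking ratios. Here we use that $1-\rho$, $\rho/q_e$ and $\rho/\Lambda(a_e+M)$ are all at least $\exp(-2M)$, and that $\Lambda(a_e+M)\le q_e\exp M$. ∎

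### A.3 Proof of Lemma 2

The network $d$ is the maximizer if its links are strong and all other dyads weak. It is a maximizer only if none of its links is weak. Hence

$$\Lambda(-M)^n\le\Pr\nolimits_\theta(D=d)\Big/\prod_{e\in d}q_e\le \exp(Mn),$$

so $\ell(\cdot;d)$ varies by at most $3Mn$ on $\Theta$. Let $\theta^*$ maximize it. By concavity,

$$\mathrm{LR}(\cdot;d)\le3Mnt\quad\text{on }(1-t)\theta^*+t\Theta,\qquad 0\le t\le1.\tag{8}$$

This set has volume $t^p|\Theta|$. Taking $t=p/(p+3Mn)$ gives

$$\exp\ell(\theta^*;d)\le \frac{\exp\kappa}{|\Theta|}\int_\Theta\exp\ell(\theta;d)\,\mathrm d\theta.$$

Summing over $d$ shows that $\mathbb E_\theta\exp\mathrm{LR}(\theta;D)\le\exp\kappa$. Markov's inequality gives the first bound.

For the second, concavity implies

$$\mathbf 1(\mathrm{LR}(\theta;d)>x)\exp\ell(\theta;d)\le \exp(-x/2)\exp\ell\big(\tfrac12(\theta+\theta^*);d\big).$$

Integrate over $\Theta$, change variables and sum over $d$. ∎

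### A.4 Proof of Theorem 2

**Step 1: curvature.** Let $d$ be feasible and $e\notin d$ slack. Then $B=B_e(d)$ has at most $m=2(1+L+\dots+L^r)$ members. Let $\mathcal N^1$ be the links of $d$ inside $B$, and let $\mathcal N^0$ be the dyads outside $d+e$ that touch $B$.

If $d'$ avoids $\mathcal N^0$, all its links touching $B$ lie in $d+e$. Adding $\mathcal N^1$ and $e$ is then feasible, and reproduces both $B$ and its induced subgraph. So this pair is a shield, and $\omega\ge c$ by Assumption 1.

Since $f(a_e+\theta'z_e)\ge cq_e$, Theorem 1 and Lemma 1 show that

$$\ell(\theta;d)+c\,\theta'\Gamma(d)\theta\ \text{ is concave on }\Theta,\qquad\Gamma(d)=\sum_{e\notin d,\ e\text{ slack}}q_ez_e(d)z_e(d)'.\tag{9}$$

**Step 2: $\Gamma(D)$ is large.** Call $e$ *exposed* if it is slack in $G$, it is weak, every link of $G$ inside $B_e(G)$ is strong, and every dyad outside $G$ touching $B_e(G)$ is weak.

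Suppose $e$ is exposed and $d$ is a maximizer. Its links touching $B_e(G)$ all lie in $G-e$. It can therefore feasibly contain, and so does contain, the strong links inside $B_e(G)$. Hence $e$ is absent and slack in $d$, with $z_e(d)=z_e(G)$. This gives

$$\Gamma(d)\succeq\Xi=\sum_eq_e\mathbf 1(e\text{ exposed})\,z_e(G)z_e(G)'.\tag{10}$$

The inequality holds for every $\theta\in\Theta$. It also holds for maximizers computed after perturbing each shock by at most one.

Condition on $G-e$, with $e$ slack. A link of $G$ is strong with conditional probability at least $\exp(-M)$. Any other dyad $g$, including $e$, is weak with conditional probability at least $\exp(-q_g\exp M)$. So $e$ is exposed with conditional probability at least $c$, and $\mathbb E\,\Xi\succeq cNI_p$ by Assumption 3.

The matrix $\Xi$ is a function of independent labels, which record the position of each $Y_g$ relative to $-M$, $0$ and $M$. Changing the label of $g$ alters the term for $e$ only if, before or after the change, $e$ is exposed and $g$ touches $B_e(G)$. An endpoint of $e$ is then joined to an endpoint of $g$ by a path of length at most $r$, all of whose agents have degree at most $L$. There are at most $2m$ such endpoints, so by Assumption 1 $\Xi$ changes by at most $C$.

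Resampling $g$ changes its label with probability at most $2q_g\exp M$. By the Efron–Stein inequality, each entry of $\Xi$ has variance at most $C\sum_gq_g\le CN$. By Chebyshev's inequality, the event $\Omega=\{\Xi\succeq cNI_p\}$ has probability at least $1-C/N$.

**Step 3: parts (i) and (ii).** On $\Omega$, (3) holds with $H=cNI_p$. Off $\Omega$, use the boundedness of $\Theta$. This gives

$$\mathbb E_\theta\|\hat\theta-\theta\|^2\le \frac CN\Big(1+\mathbb E_\theta[\mathbf 1_\Omega\,\mathrm{LR}(\theta;D)]\Big).\tag{11}$$

Both risk bounds follow from Lemma 2, since $\kappa\le C\log N$. The diameter bound is (3) applied to two points of $\mathcal C_\alpha$.

**Step 4: part (iii).** I show below that $\ell$ is differentiable and that the score $s=\nabla\ell(\theta;D)$ satisfies

$$\mathbb E_\theta\|s\|^2\le CN.\tag{12}$$

On $\Omega$, strong concavity gives $\mathrm{LR}(\theta;D)\le C\|s\|^2/N$, so the upper bound follows from (11). Also, (12) bounds the Hellinger distance between the laws of $D$ at $\theta$ and $\vartheta$ by $C\sqrt N\|\theta-\vartheta\|$. Le Cam's two-point method gives the lower bound.

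*Case (a).* If $J=0$, set $T_1=0$ and $\gamma_1=1$. Let $R_e=(Y_e+x_e'\beta)/\gamma_1$. Then $D$ maximizes $T_1(d)+\sum_{e\in d}R_e$, and never contains a dyad with $R_e\le-b-1$. So $D$ is a function, not depending on $\theta$, of the independent variables $\max(R_e,-b-1)$.

For the $e$th of these variables, the score at the atom is $O(q_e)$. At a point $y>-b-1$ the score is $O(1+|y|)$ and the density is at most $Cq_e\exp(-\underline\gamma y)$. Its Fisher information is therefore $O(q_e)$. These bounds also justify differentiating under the integral. The score of $D$ is the conditional expectation of the sum of these scores, which gives (12).

*Case (b).* Supermodularity gives $Q_\theta(d')\le Q_\theta(d\cup d')+Q_\theta(d\cap d')-Q_\theta(d)$. So $d$ is a maximizer if and only if it is at least as good as each of its subsets and supersets. Equivalently, the vector $v_e=\sigma_e(Y_e+x_e'\beta)$ lies in

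$$K_\gamma=\Big\{v:\ v(A)\ge\sum_j\gamma_jg_j(A)\ \text{ for all }A\subseteq E\Big\},\qquad g_j(A)=T_j(d\cup A)+T_j(d\setminus A)-2T_j(d).$$

Each $g_j$ is supermodular, with $g_j(\emptyset)=0$ and increments bounded by $b$. Let $\mathcal V_j\subset[-b,b]^n$ be the set of its vectors of increments along all orderings of $E$. Edmonds' greedy theorem (Schrijver, 2003, Chapter 44) gives

$$K_\gamma=\mathbb R_+^n+\sum_j\gamma_j\,\mathrm{conv}\,\mathcal V_j.$$

I parametrize this sum by a gradient map, as in Gromov (1990). Let

$$\Phi_\gamma(u)=\sum_e\exp(u_e)+\sum_j\gamma_j\log\sum_{v\in\mathcal V_j}\exp(v'u).$$

Its Hessian is positive definite and its convex conjugate has domain $K_\gamma$. So $\nabla\Phi_\gamma$ is a diffeomorphism from $\mathbb R^n$ onto the interior of $K_\gamma$ (Rockafellar, 1970, Theorem 26.5). Hence

$$\exp\ell(\theta;d)=\int\prod_ef\big(\partial_e\Phi_\gamma(u)-\sigma_e(a_e+x_e'\beta)\big)\,\det\nabla^2\Phi_\gamma(u)\,\mathrm du.$$

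Move $\theta$ at unit speed within the region where all $\gamma_j>\underline\gamma/2$. The arguments of $f$ are affine with bounded slopes, and $|(\log f)''|\le1/2$. The matrix $X=\nabla^2\Phi_\gamma$ is affine, with $\pm\dot X\preceq2X/\underline\gamma$. So the second derivative of $\log\det X$ is $-\mathrm{tr}[(X^{-1}\dot X)^2]\ge-4n/\underline\gamma^2$.

The logarithm of the integrand, plus $Cn\|\theta\|^2$, is therefore convex. By Hölder's inequality so is $\ell+Cn\|\theta\|^2$. Since $\ell$ is also concave, it is differentiable, and for $\|h\|\le\underline\gamma/4$,

$$1=\sum_d\exp\ell(\theta+h;d)\ge\mathbb E_\theta\exp\big(s'h-Cn\|h\|^2\big).$$

Taking $h=\pm cN^{-1/2}$ times each coordinate vector gives (12). ∎

### A.5 Proofs for Section 5

**Proof of Theorem 3.** Take $L=\bar L$, which only weakens Assumption 3. Every absent switchable dyad is then slack. By Lemma 1(ii), $\ell(\theta;d)-\sum_{e\in d}a_e$ changes by at most $C$ when one link changes, uniformly in $\theta$. So does $\mathrm{LR}(\theta_0;d)$. So does $\Gamma(d)$, because only dyads with an endpoint within distance $r$ of the changed link are affected. Passing through $d\cap d'$ shows that both functions are $C$-Lipschitz in $|d\triangle d'|$.

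Write $Q=Q_{\theta_0}$ and $t=\sqrt\delta$. Set $\tilde D=D$ when the hypothesis fails. Let $D'$ maximize $Q(d)-t|d\triangle\tilde D|$. It has three properties.

1. When the hypothesis holds, $t|D'\triangle\tilde D|\le Q(D')-Q(\tilde D)\le\delta N$. Hence $|D'\triangle D|\le(t+\eta)N$.
2. $D'$ is a maximizer of (1) with each shock perturbed by $\pm t$. By (10), $\Gamma(D')\succeq cNI_p$ on $\Omega$.
3. By the triangle inequality, $D'$ also maximizes $Q(d)-t|d\triangle D'|$. So if $D'=d$, then $y+t\mathbf 1$ lies in the polyhedron $K$ on which $d$ is a maximizer, in the coordinates of Appendix A.1.

To bound the probability that $y+t\mathbf 1\in K$, shift one coordinate at a time. A non-empty section of $K$ in coordinate $e$ is either the whole line or a half-line $[s,\infty)$. The logistic hazard rate is $\Lambda$, so the shift multiplies the probability of a half-line by at most $\exp(t\Lambda(s))$. If $e\notin d$, the section contains every value at which $e$ is weak, so $s\le a_e+M$. Therefore

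$$\Pr(D'=d)\le\exp\Big(t|d|+t\exp(M)\sum_eq_e+\ell(\theta_0;d)\Big)\le\exp\big(CtN+\ell(\theta_0;d)\big).$$

By Lemma 2, $\mathrm{LR}(\theta_0;D')\le CtN+\kappa+\log N$ with probability at least $1-1/N$. The Lipschitz bounds now give, with the stated probability,

$$\mathrm{LR}(\theta_0;D)\le C\log N+C(t+\eta)N,\qquad\Gamma(D)\succeq\big(c-C(t+\eta)\big)NI_p.$$

If $t+\eta$ is below a small constant, apply (9) and (3). Otherwise the claim holds because $\Theta$ is bounded. ∎

**Proof of (4).** By Assumption 2, $Q$ is additive over networks on disjoint sets of agents. Let $D^*$ be the maximizer, and let $d_\iota$ denote the part of $d$ inside group $\iota$. Deleting link $e$ lowers $Q$ by at most $(Y_e+M)_+$. Let $Z$ be the sum of these quantities over crossing dyads.

Group $\iota$ does not gain by seceding and forming $D^*_\iota$. Summing the resulting inequalities over groups gives $\sum_\iota Q(D^*_\iota)\le\sum_\iota Q(D_\iota)+2Z$. Also $Q(D^*)\le\sum_\iota Q(D^*_\iota)+Z$.

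Since $D$ has no weak links, $\sum_\iota Q(D_\iota)-Q(D)$ is at most $2M$ times the number of crossing dyads that are not weak. Finally, $\mathbb E(Y_e+M)_+$ and $\Pr(Y_e>-M)$ are both at most $q_e\exp M$. ∎

### A.6 Proof of Theorem 4

Here $M$ is bounded in $N$. Let $\mathcal N_e$ be the set of other dyads in triangles of $E$ containing $e$, so that $|\mathcal N_e|\le2\tau$. Splitting $\mathcal N_e$ into links and non-links of $d$ gives a shield for $(d-e,e)$ with $\omega\ge c$.

By Theorem 1 and Lemma 1, (3) holds with $H=c\sum_{e\in E}z_e(d)z_e(d)'$. Now $\kappa\le CN\log\lambda_N$. By Lemma 2, with probability at least $1-\exp(-N)$,

$$\sum_{e\in E}\big[(\hat\theta-\theta_0)'z_e(D)\big]^2\le CN\log\lambda_N.\tag{13}$$

Let $\psi\in\mathbb R^n$ list the number of friends in common of each dyad in $D$. Let $\mathbb V\subset\mathbb R^n$ be the span of the covariates and the agent dummies, which has dimension less than $p$. I show that $\psi$ is far from $\mathbb V$.

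Each $\mathcal N_e$ meets at most $4\tau^2$ others. So there is a set $I$ of at least $cn$ dyads whose sets $\mathcal N_e$ are non-empty and disjoint. If all of $\mathcal N_e$ is weak then $\psi_e=0$, and if all of it is strong then $\psi_e\ge1$. Each event has probability at least $c$, independently over $e\in I$.

As $v$ ranges over $\mathbb V$, Sauer's lemma shows that the pattern $(\mathbf 1(v_e\ge1/2))_{e\in I}$ takes at most $\exp(CN\log\lambda_N)$ values. For a fixed pattern, Hoeffding's inequality shows that the shocks force $\psi_e$ to the opposite side of $1/2$ for at least $cn$ dyads, except with probability $\exp(-cn)$. Each such dyad contributes at least $1/4$ to $\|\psi-v\|^2$. By a union bound, for large $N$,

$$\min_{v\in\mathbb V}\|\psi-v\|^2\ge cn$$

with probability at least $1-\exp(-N)$.

The left side of (13) is the squared norm of $(\hat\gamma-\gamma_0)\psi+\hat v$, where $\hat v\in\mathbb V$ collects the errors in $\hat\beta$ and $\hat U$. This gives the bound for $\hat\gamma$. Since $\|\psi\|^2\le\tau^2n$, it also gives $\|\hat v\|^2\le CN\log\lambda_N$. Part 3 of Assumption 4 then gives the bound for $\hat\beta$. ∎
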